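\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\B}{\mathcal{B}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\gd}{\mathfrak{g}}
\newcommand{\eps}{\varepsilon}
\newcommand{\WF}{\operatorname{WF}}

\title{Determination of a generic Lorentzian metric from local measurements of diffracted waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the linear wave equation on a globally hyperbolic spacetime of dimension $1+n\geq 3$, with sources and receivers in an arbitrarily thin neighborhood of a timelike curve. We show that a generic $C^m$ metric, $m\ge 30$, is determined by these measurements, among all $C^m$ metrics, throughout the causal diamond of the curve. The determination is up to a diffeomorphism and a conformal factor that solves the wave equation, neither of which can be detected. In the setting of the Lorentzian Calder\'on problem the factor is trivial, and we obtain uniqueness up to isometry. We also show that a generic time-dependent wave speed is determined in Cartesian coordinates. The proof has three steps. First we show that every point of a generic medium is a diffraction point whose echo cannot be imitated by multiple scattering. The rays of the diffracted waves then give the conformal class, and their amplitudes give the conformal factor. Caustics and trapped rays are allowed.
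\end{abstract}

\section{Introduction}

Let $(M,g)$ be a globally hyperbolic spacetime of dimension $1+n$, $n\geq2$, and let $V\subset M$ be an open set in which $g$ is known. For a source $f$ with compact support in $V$, let $u$ be the solution of $\Box_gu=f$ supported in the causal future of $\operatorname{supp}f$, and put $\Lambda_gf=u|_V$. We study the determination of $g$ outside $V$ from $\Lambda_g$. An example is an acoustic medium whose wave speed $v(t,x)$ changes in time and which is probed from a small patch.

For media that do not change in time, Dix \cite{Dix} proposed to find the wave speed from the curvature of reflected wave fronts. De Hoop, Holman, Iversen, Lassas and Ursin \cite{HHILU1,HHILU2} extended his method to laterally varying media with caustics. They assume that the medium contains a dense set of point diffractors, and that the singly scattered wave fronts have been extracted from the measurements. From these fronts they recover the metric along rays and then pass to Cartesian coordinates. For a recent result in which the interior point sources are likewise given, see \cite{ISTU}. Here we prove that a generic medium supplies its own diffractors, and that their echoes can be recognized in the full wave field. This frees the method from both assumptions. It also makes it applicable to time-dependent media, for which uniqueness has been open.

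The general uniqueness theorems for time-independent media come from the boundary control method \cite{BK} and Tataru's unique continuation theorem \cite{Ta}. They extend to coefficients that are analytic in time \cite{Es}, but unique continuation can fail without analyticity \cite{AB}. The problem for general time dependence is known as the Lorentzian Calder\'on problem. Boundary measurements determine the lens relation and certain light ray transforms \cite{SY}. Alexakis, Feizmohammadi and Oksanen \cite{AFO1,AFO2} recover a potential, or the conformal factor, when the conformal class is known and either satisfies a curvature bound or is close to that of Minkowski space. See \cite{FiO} for a stability result for the potential. Oksanen, Rakesh and Salo \cite{ORS} prove that the Minkowski metric itself is determined by its data, and \cite{CJLT} treats metrics whose travel times are governed by a fixed Riemannian metric. For \emph{nonlinear} wave equations, Kurylev, Lassas and Uhlmann \cite{KLU2} determine the conformal class from local data on every globally hyperbolic four-dimensional spacetime, by using wave interactions as artificial point sources. We know of no earlier result for the linear equation that determines the conformal class of a generic time-dependent metric, even from complete boundary data.

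We now introduce the notation needed to state the results. Fix a smooth manifold $M$ and an integer $m$. Let $\X$ be the set of globally hyperbolic metrics of class $C^m$ on $M$, with the Whitney $C^m$ topology. Global hyperbolicity is an open condition \cite{BM}, so $\X$ is a Baire space in which the smooth metrics are dense \cite[Chapter 2]{Hi}. A subset is \emph{residual} if it contains a countable intersection of open dense sets. Let $\mu:[-1,1]\to V$ be a future-directed timelike curve. Its \emph{diamond} is
\[
D=I^+(\mu(-1))\cap I^-(\mu(1)).
\]
By finite speed of propagation, this is the region that measurements along $\mu$ can be expected to reveal.

A second globally hyperbolic spacetime $(M',g')$ of class $C^m$ \emph{has the same data on $V$} if it contains $V$ as an open submanifold, $g'=g$ on $V$ with the same time orientation, and $\Lambda_{g'}=\Lambda_g$. Primes denote objects belonging to $(M',g')$.

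\begin{theorem}\label{thm1}
Let $n\geq2$ and $m\geq30$. There is a residual set $\mathcal G\subset\X$ with the following property. Let $g\in\mathcal G$, let $V$ and $\mu$ be arbitrary, and let $(M',g')$ be any spacetime with the same data on $V$. Then there are a $C^{m-1}$ diffeomorphism $\Phi:D\to D'$ and a positive function $\Omega$ on $D$ such that
\begin{equation}\label{gauge}
\Phi^*g'=\Omega^{4/(n-1)}g,\qquad \Box_g\Omega=0,\qquad \Phi=\mathrm{id}\ \text{ and }\ \Omega=1\ \text{ near }\mu .
\end{equation}
\end{theorem}

Only $g$ is generic. The metric $g'$ need not be generic or close to $g$, and $M'$ is unknown. Conversely, \eqref{gauge} implies that the data agree on a neighborhood of $\mu$ in $D$, by \eqref{conj} below. The theorem therefore identifies exactly the information that these data contain. The conformal gauge is the one behind the counterexamples in \cite{LO}. It disappears when the initial state of the medium is known.

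\begin{corollary}\label{cor}
Let $g\in\mathcal G$ and let $(M',g')$ have the same data on $V$. Suppose that $V$ contains a timelike curve $\mu:\R\to V$ with $I^+(\mu)\cap I^-(\mu)=M$. Suppose also that $M$ and $M'$ share a connected open set $V_1\supset V$ on which $g=g'$, and that $V_1$ contains a spacelike Cauchy hypersurface of $M$. Then $(M,g)$ is isometric to the region $I^+(\mu)\cap I^-(\mu)$ of $(M',g')$, by a map that is the identity on $V_1$.
\end{corollary}

This covers the Calder\'on problem for two metrics on $\R\times\R^n$ that agree outside $(0,\infty)\times N$, where $N$ is a bounded smooth domain and $\R\times\p N$ is timelike, provided that the exterior of the cylinder $\R\times N$ contains a curve $\mu$ as above. Indeed, suppose that the Dirichlet-to-Neumann maps agree. A $g$-wave with an exterior source becomes a $g'$-wave when its interior part is replaced by the $g'$-solution with the same boundary values. Hence the data agree on the exterior.

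Our second theorem concerns the acoustic equation
\begin{equation}\label{ac}
\p_t\big(v(t,x)^{-2}\p_tu\big)-\Delta u=f\qquad\text{in }\R\times\R^n ,
\end{equation}
whose light cones are those of $-v^2dt^2+dx^2$. Let $D_0$ be the union, over all $t$, of the connected component of $D\cap(\{t\}\times\R^n)$ that meets $\mu$.

\begin{theorem}\label{thm2}
Let $n\geq2$ and $m\geq10$. In the space of bounded positive $C^m$ functions on $\R\times\R^n$, with the Whitney topology, there is a residual set of wave speeds $v$ with the following property. If $v'$ is any function in this space for which \eqref{ac} has the same data on $V$, then $v'=v$ on $D_0$. In particular, if $V$ contains the time axis and $\inf v>0$, then $v'=v$ everywhere.
\end{theorem}

The proofs use the fact that a generic $C^m$ medium has fine structure everywhere. They do not decide uniqueness for an individual $C^\infty$ metric.

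Several ideas are adapted from earlier work. Broken geodesics were used as data in \cite{KLU1}. Earliest observation times and the exhaustion of a diamond come from \cite{KLU2}. Integrals along broken light rays were used to find lower order terms of nonlinear equations in \cite{CLOP,FO}. The use of small heterogeneities to estimate a background speed is familiar in imaging, and is analyzed for a constant background in \cite{GGGM}.

The paper is organized as follows. Section~\ref{sec:prelim} collects facts about rays and waves. In Section~\ref{sec:1} we pass from the measurements to broken rays. Section~\ref{sec:2} determines the conformal class, and Section~\ref{sec:3} the conformal factor. The theorems are proved in Section~\ref{sec:proofs}, and Section~\ref{sec:conc} concludes. An appendix gives the expansion of Gaussian beams used in Section~\ref{sec:3}.

\section{Preliminaries}\label{sec:prelim}

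Until Section~\ref{sec:3} we assume only that $m\geq10$. We put $\sigma=m-4$.

\subsection{Rays}

A \emph{ray} is a future-directed null geodesic, usually regarded as unparametrized. We write $x\ll z$ and $x\leq z$ for the chronological and causal relations. We use the following standard facts \cite{BEE}, whose proofs need only a few derivatives of the metric. The relation $\leq$ is a closed partial order, and inextendible rays leave every compact set. A causal curve with a corner joins chronologically related points. If $x\leq z$, $x\neq z$ and $x\not\ll z$, then $x$ is joined to $z$ by an achronal ray. In a sufficiently small neighborhood of any point, two distinct rays meet at most once.

\begin{lemma}\label{achr}
Let the ray $c$ be achronal on $[0,1]$, and let $0<\eps<1$. There is $\delta>0$ such that every ray sufficiently close to $c$ is achronal on $[\eps,1+\delta]$.
\end{lemma}

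\begin{proof}
The points $c(\eps)$ and $c(1)$ are not conjugate, and $c$ is the only causal geodesic joining them, since otherwise $c(0)\ll c(1)$. Suppose that $c_j\to c$, $\delta_j\to0$ and $c_j(\eps)\ll c_j(1+\delta_j)$. Timelike geodesics joining these points must then converge to $c$. This contradicts the local injectivity of $(x,\xi)\mapsto(x,\exp_x\xi)$.
\end{proof}

A \emph{conformal map} will mean a time orientation preserving local $C^{m-1}$ diffeomorphism $\Phi$ into $M'$ such that $\Phi^*g'$ is a positive multiple of $g$. Such a map takes rays to rays.

\begin{lemma}\label{cont}
Two conformal maps that are defined near a ray segment, and agree near one of its endpoints, agree near the whole segment.
\end{lemma}

\begin{proof}
Suppose that $\Phi_1=\Phi_2$ near $c([0,s))$. Through a point $x$ near $c(s)$ take two distinct rays close to $c$. Both enter the region where the maps agree. Hence $\Phi_1(x)$ and $\Phi_2(x)$ lie on the same two distinct rays of $M'$. Both points are near $\Phi_1(c(s))=\Phi_2(c(s))$, so they are equal.
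\end{proof}

\subsection{Waves}

It is convenient to treat sources and potentials as densities. We write
\[
P_g=\p_j\,\gd^{jk}\p_k=|\det g|^{1/2}\,\Box_g,\qquad \gd^{jk}=|\det g|^{1/2}g^{jk}.
\]
Since $n\geq2$, the density $\gd$ determines $g$ smoothly. Up to sign, the operator in \eqref{ac} is $P_g$ for $g=v^{-2/(n-1)}(-v^2dt^2+dx^2)$.

Let $G_{g,q}$ be the retarded inverse of $P_g+q$. Its transpose $G_{g,q}^t$ is the advanced inverse. Put
\[
\B_{g,q}(f,k)=\int (G_{g,q}f)\,k ,
\]
and omit $q$ when it is zero. Equality of the data means that $\B_g=\B_{g'}$ for $f,k$ supported in $V$. Energy estimates and duality show that $G_g:H^s_{\rm comp}\to H^{s+1}_{\rm loc}$ for integers $|s|\leq\sigma$. They also show that, for fixed smooth $f$ and $k$, the number $\B_{g,q}(f,k)$ depends continuously on $g\in\X$ and $q\in L^\infty_{\rm loc}$.

Suppose that $P_{g_1}+q_1=P_{g_0}+q_0+R$, where the coefficients of $R$ are supported in a fixed compact set. With $u=G_{g_0,q_0}f$ and $w=G^t_{g_0,q_0}k$, the identity $G_1=G_0-G_0RG_0+G_0RG_1RG_0$ gives
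\begin{equation}\label{born}
\B_{g_1,q_1}(f,k)=\B_{g_0,q_0}(f,k)-\int w\,Ru+O\big(\|Ru\|_{L^2}\|Rw\|_{L^2}\big).
\end{equation}
The constant is uniform for $g_1$ near $g_0$ and bounded $q_1$.

Let $\WF^s$ denote the $H^s$ wave front set. We use the following case of the theorem of Bony \cite{Bo} on propagation of singularities; see also \cite[Chapter 3, Section 11]{Tay}.

\begin{quote}
(P) \emph{If $g\in C^m$ and $u\in H^{5-m}_{\rm loc}$, then $\WF^1(u)\setminus\WF^0(P_gu)$ consists of null covectors, and is invariant under the bicharacteristic flow in the complement of $\WF^0(P_gu)$.}
\end{quote}

The paradifferential theorem applies because, for such $u$, replacing the coefficients of $P_g$ by paraproducts changes $P_gu$ only by an element of $L^2_{\rm loc}$.

\subsection{Gaussian beams}\label{beams}

We recall the construction in \cite{Ra}. Along a compact ray segment $a$ there are a complex phase $\varphi$ and an amplitude $A$, supported in an arbitrarily thin tube, with the following properties. On $a$ we have $\nabla\varphi=\dot a$ and $A\neq0$. Moreover $\operatorname{Im}\varphi\asymp\operatorname{dist}(\cdot,a)^2$, and
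\[
u_h=h^{-n/4}Ae^{i\varphi/h}\quad\text{satisfies}\quad \|P_gu_h\|_{L^2}=O(h^{-1/2})\quad\text{as }h\to0.
\]
The $H^1$ norm of $u_h$ is of order $h^{-1}$ in every neighborhood of a point of $a$. The phase and amplitude are obtained from ordinary differential equations along $a$, and conjugate points cause no difficulty. At one point the covariant Hessian of $\varphi$ may be any symmetric form that annihilates $\dot a$ and whose imaginary part is positive definite modulo $\dot a$. If $g$ is smooth, lower order terms in $A$ make the error $O(h^\infty)$ in every Sobolev norm.

Let $\chi$ rise from $0$ to $1$ along a short piece of $a$, and put $f_h=[P_g,\chi]u_h$. On any given compact set we then have
\begin{equation}\label{launch}
G_gf_h=\chi u_h+O_{H^1}(h^{-1/2}),
\end{equation}
provided that $a$ is prolonged until it leaves the causal past of that set. For smooth $g$ the error is $O(h^\infty)$ in every Sobolev norm. We say that $f_h$ \emph{launches} the beam. Backward beams are launched in the same way by $G_g^t$.

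\section{Step 1: From waves to broken rays}\label{sec:1}

If $a$ is a ray through $y\in V$, we write $a^+$ for its maximal closed part from $y$ onward. We write $a'$ for the $g'$-ray with the same direction at $y$. For a ray $b$ through $z\in V$, the past part $b^-$ and the counterpart $b'$ are defined in the same way.

The pair $(a,b)$ is a \emph{broken ray} from $y$ to $z$, with \emph{vertex} $x$, if the two rays pass through $x$ in different directions, with $x$ strictly after $y$ and strictly before $z$.

\begin{lemma}\label{direct}
If $g$ and $g'$ have the same data on $V$, then $a^+\cap V=a'^+\cap V$ and $b^-\cap V=b'^-\cap V$.
\end{lemma}

\begin{proof}
Choose beams along $a$ and $a'$ that coincide near $y$. The same source $f_h$, placed just before $y$, launches both. By \eqref{launch}, the two beams differ by $O(h^{-1/2})$ in $H^1_{\rm loc}(V)$. Near a point of $V$ that lies on only one of the half-rays, their difference would have norm of order $h^{-1}$. The second assertion follows by transposition.
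\end{proof}

A \emph{cone} is a set $\Gamma=O\times C$ of covectors, where $O$ is a relatively compact coordinate ball and $C=-C$ is an open cone in $\R^{1+n}\setminus0$. We fix a countable family of cones such that each nonzero covector of $M$ lies in arbitrarily small members, and we use only these. For $f\in C_c^\infty(O)$ put
\[
\|f\|_\Gamma^2=\int_C(1+|\xi|^2)^{-\sigma}|\hat f|^2\,d\xi+\int_{\R^{1+n}\setminus C}|\hat f|^2\,d\xi .
\]
A pair of cones $\Gamma_\pm=O_\pm\times C_\pm$ is \emph{silent} for $g$ if, for some constant $L$,
\begin{equation}\label{silent}
|\B_g(f,k)|\leq L\,\|f\|_{\Gamma_-}\|k\|_{\Gamma_+},\qquad f\in C_c^\infty(O_-),\ k\in C_c^\infty(O_+).
\end{equation}
For cones over $V$ this is a property of the data.

Silence expresses a gain of almost $2m$ derivatives, whereas one scattering by a generic $C^m$ medium gains only about $m$. The next two results exploit this gap.

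\begin{lemma}\label{upper}
Let $g$ be any globally hyperbolic $C^m$ metric. If $a^+\cap b^-=\emptyset$, then all sufficiently small cones $\Gamma_-$ and $\Gamma_+$ about the covectors of $a$ at $y$ and of $b$ at $z$ form a silent pair.
\end{lemma}

\begin{proof}
Let $S_-$ be the union of $\overline{O_-}$ and all future half-rays issuing from $\overline{\Gamma_-}$. Define $S_+$ in the same way, using past half-rays from $\overline{\Gamma_+}$. These sets are closed. They can meet only in the compact set $S=J^+(\overline{O_-})\cap J^-(\overline{O_+})$, so they are disjoint when the cones are small.

Let $f$ belong to the completion of $C_c^\infty(O_-)$ in $\|\cdot\|_{\Gamma_-}$. Then $f\in H^{-\sigma}$ and $\WF^0(f)\subset\overline{\Gamma_-}$. The wave $u=G_gf$ lies in $H^{5-m}_{\rm loc}$, and every ray leaves its support when followed into the past. By (P), $u\in H^1_{\rm loc}(M\setminus S_-)$. By the closed graph theorem, the $H^1$ norm of $u$ on each compact subset of $M\setminus S_-$ is at most $C\|f\|_{\Gamma_-}$. The corresponding statement holds for $w=G^t_gk$ outside $S_+$.

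Take a smooth function $\chi$ that equals $1$ near $S_-$ and $0$ near $S_+$. For smooth $f$ and $k$,
\[
\B_g(f,k)=\int(1-\chi)u\,P_gw=-\int w\,[P_g,\chi]u .
\]
The last integrand is supported in the compact set $S\cap\operatorname{supp}d\chi$, which avoids both $S_-$ and $S_+$. The two bounds therefore give \eqref{silent}.
\end{proof}

A broken ray goes \emph{from $\Gamma_-$ to $\Gamma_+$} if its covectors at $y$ and $z$ lie in these cones. We call $g$ \emph{diffractive} if no pair of cones joined by a broken ray is silent.

\begin{proposition}\label{generic}
The diffractive metrics are residual in $\X$. The wave speeds whose metric is diffractive are residual in the space of Theorem~\ref{thm2}.
\end{proposition}

\begin{proof}
Fix $\Gamma_\pm$ and an integer $L$. The metrics that have a broken ray from $\Gamma_-$ to $\Gamma_+$ form an open set, as one sees by keeping the vertex fixed. Those among them that satisfy \eqref{silent} form a relatively closed subset $Z$. There are countably many such sets, so it suffices to show that $Z$ has no interior.

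Suppose that it has an interior point. Then it has a smooth one, $g_0$. Take a broken $g_0$-ray from $\Gamma_-$ to $\Gamma_+$, with vertex $x_0$. Launch a forward beam along $a$ and a backward beam along $b$, with phases $\varphi$ and $\psi$. Use sources $f_h\in C_c^\infty(O_-)$ and $k_h\in C_c^\infty(O_+)$ of small support, and put $u=G_{g_0}f_h$ and $w=G^t_{g_0}k_h$.

The sources are $O(h^{-1})$ in $L^2$. By nonstationary phase, their Fourier transforms are negligible outside the respective sets $\{\xi\in C_\mp:|\xi|\geq c/h\}$. Hence
\begin{equation}\label{small}
|\B_g(f_h,k_h)|\leq Ch^{2\sigma-2}=Ch^{2m-10}\qquad\text{for all }g\in Z.
\end{equation}

Let $\kappa=\gd_0$ in the case of $\X$, and $\kappa=\p_t\otimes\p_t$ in the acoustic case. In both cases $\kappa(d\varphi,d\psi)\neq0$ at $x_0$. Let $\rho$ be a cutoff of small support that equals $1$ near $x_0$, and put
\[
\delta=\rho\,e^{-i\operatorname{Re}(\varphi+\psi)/h}\,\kappa .
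\]
Since $\operatorname{Im}(\varphi+\psi)\asymp|x-x_0|^2$ on the support of $\rho$, we have
\[
\Big|\int\delta^{jk}\,\p_ju\,\p_kw\Big|\asymp h^{-2}\,h^{-n/2}\,h^{(n+1)/2}=h^{-3/2}.
\]
For each $h$, replace $\delta$ by whichever of its real and imaginary parts preserves this lower bound.

Put $\gd_h=\gd_0+\eps\delta$, where $\eps=h^{m+1/2}$. The perturbation has fixed compact support and is $O(h^{1/2})$ in $C^m$. Thus $g_h\in Z$ for small $h$. The remainder in \eqref{born} is $O(\eps^2h^{-4})$, so
\[
|\B_{g_h}(f_h,k_h)-\B_{g_0}(f_h,k_h)|\geq ch^{m-1}.
\]
Since $m\geq10$, this contradicts \eqref{small}.
\end{proof}

Suppose now that $g$ is diffractive and that $g'$ has the same data on $V$. Lemma~\ref{direct}, and Lemma~\ref{upper} applied to $g'$, give the following two facts.

\begin{itemize}
\item[(R1)] Corresponding half-rays issuing from $V$ have the same intersection with $V$.
\item[(R2)] If $(a,b)$ is a broken $g$-ray with both ends in $V$, then $a'^+\cap b'^-\neq\emptyset$.
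\end{itemize}

We do not know the converse of (R2), because $g'$ need not be diffractive.

\section{Step 2: Determination of the conformal class}\label{sec:2}

This section is purely geometric.

\begin{proposition}\label{geom}
Suppose that $g=g'$ on $V$ and that {\rm(R1)} and {\rm(R2)} hold. Then there is a conformal diffeomorphism $\Phi:D\to D'$ that is the identity near $\mu$.
\end{proposition}

\subsection{Focusing at a diffraction point}

\begin{lemma}\label{local}
Let $(a,b)$ be a broken ray with ends in $V$ and vertex $x_0$. Suppose that $a'^+$ and $b'^-$ meet at exactly one point $x_0'$, and have different directions there. Then there is a conformal map $\Phi$ near $x_0$, with $\Phi(x_0)=x_0'$, that has the following property. If $x$ is near $x_0$ and $d$ is a ray through $x$ close to $a$ or to $b$, then $d'$ passes through $\Phi(x)$.
\end{lemma}

\begin{proof}
Parametrize the nearby broken rays by the vertex $x$ and the two null covectors $\xi,\eta$ at $x$. By (R2) their counterparts meet, and by compactness they meet near $x_0'$. Since the two directions are independent, the meeting point $X(x,\xi,\eta)$ is unique. It is of class $C^{m-1}$, by the implicit function theorem applied to two of the equations of intersection. Transport $\xi$ and $\eta$ to $V$ by the $g$-flow, and from there to $X$ by the $g'$-flow. Call the results $\xi'$ and $\eta'$.

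On the set of null covectors, the canonical one-form is invariant under the geodesic flow and annihilates its generator. Consequently
\begin{equation}\label{contact}
\xi'(dX)=\xi(dx),\qquad \eta'(dX)=\eta(dx).
\end{equation}
If only $\eta$ varies, then $X$ moves along a fixed ray with covector $\xi'$, and $\eta'(dX)=0$. Independent null vectors are not orthogonal, so $dX=0$. The same holds if only $\xi$ varies. Thus $X=\Phi(x)$ depends only on $x$.

By \eqref{contact}, $d\Phi^T\xi'=\xi$ for all $\xi$ in an open subset of the null cone. These covectors span $T_x^*M$, so $d\Phi$ is invertible. The dual form of $\Phi^*g'$ vanishes on an open subset of the irreducible quadric $g^{-1}(\xi,\xi)=0$, so it is a multiple of $g^{-1}$. The multiple is positive by comparison of signatures. Finally, $\xi$ and $\xi'$ have the same time orientation.
\end{proof}

In the presence of conjugate points, $a'$ and $b'$ may meet several times. To avoid this we use first arrivals and enlarge the diamond gradually.

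\subsection{Induction over diamonds}

For $x\in D$ put
\[
\tau^-(x)=\max\{s:\mu(s)\leq x\},\qquad \tau^+(x)=\min\{s:x\leq\mu(s)\}.
\]
These functions are continuous. If $x\notin\mu$, there are achronal rays from $\mu(\tau^-(x))$ to $x$ and from $x$ to $\mu(\tau^+(x))$. We call them the incoming and outgoing \emph{optimal rays} at $x$. As $x_j\to x$, optimal rays at $x_j$ have subsequences that converge to optimal rays at $x$. If $x\in\mu$, they shrink to a point. For $-1<\alpha\leq\beta<1$ write
\[
D(\alpha,\beta)=\{\tau^->\alpha,\ \tau^+<\beta\},\qquad K(\alpha,\beta)=\{\tau^-\geq\alpha,\ \tau^+\leq\beta\}
\]
for the open and closed diamonds with tips $\mu(\alpha)$ and $\mu(\beta)$.

A \emph{continuation} along an optimal ray is a conformal map, defined near that ray, which is the identity near its endpoint on $\mu$. Its germ is unique by Lemma~\ref{cont}.

Call $[\alpha,\beta]$ \emph{matched} if, for some $\eps>0$, there is a conformal diffeomorphism
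\[
D(\alpha-\eps,\beta+\eps)\to D'(\alpha-\eps,\beta+\eps)
\]
that is the identity near $\mu$. Such a map preserves $\tau^\pm$ and is a continuation along every optimal ray in its domain. Hence the maps belonging to different intervals agree on their common domains. To prove Proposition~\ref{geom} it is therefore enough to show that every interval is matched.

Being matched is an open condition. It holds when $\alpha=\beta$, since small diamonds lie in $V$. If some interval is not matched, we can thus choose an unmatched interval $[\alpha,\beta]$, with $\alpha<\beta$, all of whose proper subintervals are matched. Put
\[
y=\mu(\alpha),\quad z=\mu(\beta),\quad K=K(\alpha,\beta),\quad W=K\cap\big(I^+(y)\cup I^-(z)\big),\quad E=K\setminus W .
\]
The \emph{edge} $E$ is the set where $\tau^-=\alpha$ and $\tau^+=\beta$. The proper subintervals provide a conformal map $\Phi$ near $W$. It maps $W$ homeomorphically onto $W'$ and preserves $\tau^\pm$. We shall extend it across the edge.

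\begin{lemma}\label{edge}
Let $x\in E$, and let $a$ and $b$ be incoming and outgoing optimal rays at $x$. Then continuations along $a$ and $b$ exist, have the same germ at $x$, and send $x$ into $E'$.

If $a$ and $b$ form a single ray $c$ from $y$ to $z$, both are restrictions of a conformal map defined near $c$ that takes $c$ bijectively onto $c'$.
\end{lemma}

\begin{proof}
\emph{Case 1: there is a corner at $x$.} Move the two ends slightly inward along the rays, keeping them in $V$. By (R2), the shortened half-rays $a'^+$ and $b'^-$ have a common point $x'$, and $x'\neq y,z$. They have a corner at $x'$, since otherwise (R1) would show that $a$ and $b$ are the same ray. Hence
\[
a'[y,x')\subset I^-(z),\qquad b'(x',z]\subset I^+(y),
\]
and both of these segments lie in $W'$. Since $x\in E$, their preimages under $\Phi$ lie in $a[y,x)$ and $b(x,z]$ respectively.

If $x'$ belonged to $W'$, its preimage would lie in $a[y,x]\cap b[x,z]=\{x\}$. This is impossible, because $x\notin W$. So $x'\in E'$. It follows that $x'$ is the first point of $a'$ outside $I^-(z)$, and the meeting point is therefore unique. Since $a[y,x)\subset I^-(z)$, we also see that $\Phi$ maps $a[y,x)$ onto $a'[y,x')$.

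Lemma~\ref{local} now gives a conformal map $\Phi_x$ near $x$. Consider a point of $a$ shortly before $x$, and let $x_1$ be near that point. Both $\Phi(x_1)$ and $\Phi_x(x_1)$ are close to $x'$. Both lie on $d'$ for every ray $d$ through $x_1$ that is close enough to $a$. Hence they are equal. Thus $\Phi$ and $\Phi_x$ combine to give a continuation along $a$. The same argument applies to $b$.

\emph{Case 2: the rays form a single ray $c:[0,1]\to M$.} We have $c\cap E=c([s_1,s_2])$, where $0<s_1\leq s_2<1$ and
\[
c\cap I^-(z)=c([0,s_1)),\qquad c\cap I^+(y)=c((s_2,1]).
\]
By (R1), $c'$ also runs from $y$ to $z$; parametrize it by $[0,1]$. The map $\Phi$ takes the two displayed segments onto the corresponding segments $c'([0,s_1'))$ and $c'((s_2',1])$. These are disjoint because $\Phi$ is injective, so $s_1'\leq s_2'$. The ray $c$ is achronal on $[0,s_2]$ and on $[s_1,1]$. Likewise $c'$ is achronal on $[0,s_2']$ and on $[s_1',1]$.

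We consider rays close to $c$, with their ends placed in $V$ near two fixed points slightly inside the ends of $c$. By (R1), the counterpart of such a ray is the same whichever end is used to define it. We make the following claim.
\begin{quote}
If two distinct rays $d_1,d_2$ are sufficiently close to $c$, and cross sufficiently near $c([s_1,s_2])$, then $d_1'^+$ and $d_2'^-$ meet exactly once.
\end{quote}
They meet by (R2). Let $d_1,d_2$ tend to $c$, and let their crossing point tend to $c([s_1,s_2])$. The meeting points of the counterparts then accumulate on $c'$.

Suppose that they accumulate at $c'(s')$ with $s'<s_1'$. Applying $\Phi^{-1}$, we find that $d_1$ and $d_2$ meet a second time, near a point $c(s)$ with $0<s<s_1$. Then $d_1$ ceases to be achronal immediately after the later of the two crossings. This contradicts Lemma~\ref{achr}, applied to $c$ on $[0,s_2]$. The case $s'>s_2'$ is excluded by reversing time. So all meeting points lie near $c'([s_1',s_2'])$. Lemma~\ref{achr}, applied to $c'$ on $[0,s_2']$, shows that there cannot be two of them. This proves the claim.

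By Lemma~\ref{local}, for a fixed crossing point $x_1$ the meeting point is a locally constant function of $(d_1,d_2)$. It is also symmetric in $d_1$ and $d_2$. The unordered pairs of distinct directions in a small ball form a connected set, also when $n=2$. Hence the meeting point depends only on $x_1$. By Lemma~\ref{local} again, it defines a conformal map near $c([s_1,s_2])$.

Near the points of $c$ just before $c(s_1)$ or just after $c(s_2)$, the point $\Phi(x_1)$ is itself a meeting point. The new map therefore agrees with $\Phi$ there. We obtain a conformal map near all of $c$ that is the identity near both ends. It maps $c$ monotonically onto $c'$, and $c([s_1,s_2])$ onto $c'([s_1',s_2'])\subset E'$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{geom}]
Lemma~\ref{edge} applies to every pair consisting of an incoming and an outgoing optimal ray at $x\in E$. So the continuations along all optimal rays at $x$ have the same germ there. This is also true at the points of $W\setminus\mu$. An optimal ray at a nearby point is close to an optimal ray at $x$, and so lies in the domain of one of these continuations. Thus continuation along optimal rays defines a single conformal map $\Phi$ on a neighborhood of $K$. It satisfies $\Phi(W)=W'$ and $\Phi(E)\subset E'$.

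\emph{The map takes $K$ onto $K'$.} Let $x'\in E'$, and take incoming and outgoing optimal rays at $x'$. If they have a corner, then $x'$ lies in the closure of $W'$, which is contained in the compact set $\Phi(K)$. Otherwise they form a ray $c'$ from $y$ to $z$. By (R1), $c$ also runs from $y$ to $z$. It meets $E$, since otherwise $c'=\Phi(c)\subset W'$. Lemma~\ref{edge} then gives $x'\in\Phi(c)$.

\emph{The map is injective on $K$.} It is enough to consider $x_1,x_2\in E$ with the same image $x'$. Let $a$ be an incoming optimal ray at $x_1$, and $b$ an outgoing optimal ray at $x_2$. If $a'$ and $b'$ have no corner at $x'$, then by (R1) the points $x_1,x_2$ lie on one ray from $y$ to $z$. In this case $x_1=x_2$ by Lemma~\ref{edge}.

If there is a corner, each point of $a'$ just before $x'$ is joined to each point of $b'$ just after $x'$ by a timelike curve in $W'$. Applying $\Phi^{-1}$ and passing to the limit, we get $x_1\leq x_2$. So $x_1\le x_2$ in both cases. By symmetry $x_2\leq x_1$, and hence $x_1=x_2$.

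It follows that $\Phi$ is a diffeomorphism between neighborhoods of $K$ and $K'$. For small $\eps$ these neighborhoods contain $K(\alpha-\eps,\beta+\eps)$ and $K'(\alpha-\eps,\beta+\eps)$. Since $\Phi$ and its inverse preserve timelike curves and fix $\mu$, the interval $[\alpha,\beta]$ is matched. This contradiction proves the proposition.
\end{proof}

\section{Step 3: Determination of the conformal factor}\label{sec:3}

If $\tilde g=\Omega^{4/(n-1)}g$, then $\tilde\gd=\Omega^2\gd$, and
\begin{equation}\label{conj}
\Omega^{-1}P_{\tilde g}\,\Omega^{-1}=P_g+q,\qquad q=-\Omega^{-1}P_g\Omega .
\end{equation}
We must therefore show that a generic medium cannot hide a potential.

A potential changes a diffracted wave by its integrals along the two legs of the broken ray. It also scatters waves itself, and this second effect might cancel the first. We separate the two effects by comparing two pairs of rays with the same vertex and the same total frequency.

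In this section $m\geq30$, and we put
\[
r=m-4,\qquad J=(r-4)/2.
\]
A broken ray is \emph{simple} if $a^+\cap b^-$ consists of the vertex alone. This property persists under small changes of the metric and of the broken ray.

\begin{proposition}\label{pot}
For all $g$ in a residual subset of $\X$ the following holds. Let $q$ be a real $C^r$ potential of compact support that vanishes near $\overline{O_-}\cup\overline{O_+}$. Suppose that
\begin{equation}\label{same}
\B_{g,q}=\B_g\quad\text{on }C_c^\infty(O_-)\times C_c^\infty(O_+).
\end{equation}
Then $q$ vanishes at the vertex of every simple broken ray from $\Gamma_-$ to $\Gamma_+$.
\end{proposition}

\begin{proof}
Fix an auxiliary Riemannian metric, a countable base of coordinate balls $U$, and an exhaustion of $M$ by compact sets $M_L$. Fix $\Gamma_\pm$, $U$ and an integer $L$. The metrics that have a simple broken ray from $\Gamma_-$ to $\Gamma_+$ with vertex in $U$ form an open set. Let $Z$ consist of those among them for which \eqref{same} holds with some real $q$ such that
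\[
\operatorname{supp}q\subset M_L,\quad \|q\|_{W^{r,\infty}}\leq L,\quad \operatorname{dist}(\operatorname{supp}q,O_-\cup O_+)\geq 1/L,\quad |q|\geq1/L\ \text{ on }U .
\]
By the Arzel\`a--Ascoli theorem, $Z$ is relatively closed. Every metric for which the proposition fails lies in one of these countably many sets. So it suffices to show that $Z$ has no interior. Suppose that $g_0$ is a smooth interior point.

\medskip\noindent
\emph{1. The rays.} Take a simple broken $g_0$-ray $(a,b)$ with vertex $x_0\in U$. Take a second vertex $x_1$ slightly later on $a$, with the segment between them in $U$, and an outgoing ray from $x_1$ close to $b$. Fix future-directed affine parameters. For each vertex $x_\nu$ and each $\lambda\in\{1,2\}$, let $\xi$ be $\lambda$ times the covector of $a$, and let $\eta$ be the covector of the outgoing ray. This gives four \emph{configurations}.

In each configuration $\zeta=\xi+\eta$ is timelike. Choose normal coordinates $x=(x^0,\bar x)$ at the vertex, in the rest frame of $\zeta$. The vectors dual to $\xi$ and $\eta$ are then $c(1,\omega)$ and $c(1,-\omega)$, with $c>0$ and $|\omega|=1$. Replace $\omega$ by a different unit vector close to it. This gives a second simple broken ray from $\Gamma_-$ to $\Gamma_+$, whose covectors satisfy $\tilde\xi+\tilde\eta=\zeta$. Choose a real symmetric tensor $\kappa$ such that
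\[
\kappa(\xi,\eta)=1,\qquad\kappa(\tilde\xi,\tilde\eta)=0 .
\]

For each of the two pairs of rays, choose beam phases $\varphi,\psi$ that vanish at the vertex and whose quadratic parts there are
\[
\tfrac i4\big((x^0\mp\omega\cdot\bar x)^2+|\bar x|^2-(\omega\cdot\bar x)^2\big).
\]
Here $\omega$ is the unit vector of the pair in question, and the upper sign belongs to $\varphi$. For both pairs we then have
\begin{equation}\label{phase}
\varphi+\psi=\zeta\cdot x+\tfrac i2|x|^2+O(|x|^3).
\end{equation}

\medskip\noindent
\emph{2. The perturbation.} Let $\delta$ be the sum of the tensors $\rho\,\kappa\cos(\zeta\cdot x/h)$ over the four configurations, where $\rho$ is a cutoff of small support that equals $1$ near the vertex. Put $\gd_h=\gd_0+\eps\delta$ with $\eps=h^{m+1/2}$. For small $h$ we have $g_h\in Z$. Let $q=q_h$ be an associated potential. All estimates below are uniform in $q$.

Mollify $q$ at scale $h^{3/4}$, using a partition of unity and a compactly supported kernel whose moments of orders $1,\dots,r$ vanish. This gives $q=q^\flat+q^\sharp$. The function $q^\flat$ is bounded in $C^r$ and vanishes on $O_\pm$, and
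\[
|\p^\gamma q^\flat|\leq C_\gamma h^{-3|\gamma|/4},\qquad \|q^\sharp\|_{L^\infty}=O(h^{3r/4}).
\]

Fix one configuration, and consider either of its two pairs of rays. The appendix provides a source $f$ that launches a forward beam whose leading amplitude at the vertex is a prescribed polynomial $p$ in $X=x/\sqrt h$. Any polynomial that is constant in the direction of the ray is allowed. Likewise a source $k$ launches a backward beam with polynomial $p'$. The sources do not depend on $q$. We write
\[
u=G_{g_0}f,\qquad w=G^t_{g_0}k,\qquad u^\flat=G_{g_0,q^\flat}f,\qquad w^\flat=G^t_{g_0,q^\flat}k .
\]

\medskip\noindent
\emph{3. The smoothed potential produces no echo.} We claim that
\begin{equation}\label{noecho}
\B_{g_0}(f,k)=O(h^\infty),\qquad \B_{g_0,q^\flat}(f,k)=O(h^\infty).
\end{equation}
Put $T_l=(G_{g_0}q^\flat)^lG_{g_0}f$. A derivative of $q^\flat$ costs only $h^{-3/4}$, so multiplication by $q^\flat$ does not enlarge semiclassical wave front sets. The metric $g_0$ is smooth. Hence, on compact sets, each $T_l$ is microlocalized on the lift of the incoming half-ray, at frequency of order $1/h$. Since $G_{g_0}$ gains one derivative, it follows that $T_l=O(h^l)$ in $L^2_{\rm loc}$.

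The broken ray is simple, so $T_l=O(h^\infty)$ on the support of $k$. The identity
\[
u^\flat=\sum_{l<N}(-1)^lT_l+(-1)^NG_{g_0,q^\flat}\,q^\flat T_{N-1},
\]
with $N$ arbitrary, proves \eqref{noecho}.

\medskip\noindent
\emph{4. Cancelling the scattering by $q^\sharp$.} By \eqref{exp}, \eqref{phase} and Taylor's formula,
\begin{equation}\label{prod}
u^\flat w^\flat=h^{-n/2}\rho\,e^{i\zeta\cdot x/h}e^{-|X|^2/2}\Big(pp'+\sum_{1\leq j<2J}h^{j/2}p_j\Big)+O(h^J)\quad\text{in }L^1_{\rm loc}.
\end{equation}
The $p_j$ are polynomials in $X$ of bounded degree. Their coefficients depend on $q^\flat$ but are bounded. The exponential factors are the same for the two pairs of rays.

For the second pair, the products $pp'$ span all polynomials in $X$. Indeed, every linear form is the sum of one that annihilates the incoming direction and one that annihilates the outgoing direction. Start with the first pair and $p=p'=1$, and cancel the terms of \eqref{prod}, one order at a time, by products belonging to the second pair. We obtain a bounded number of pairs of sources $(f_l,k_l)$ and bounded coefficients $c_l$ such that
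\begin{equation}\label{annih}
\sum_lc_l\,u_l^\flat w_l^\flat=O(h^J)\quad\text{in }L^1_{\rm loc}.
\end{equation}
The term $l=0$ is the starting term, with $c_0=1$. All other terms belong to the second pair.

\medskip\noindent
\emph{5. The remaining signal.} Expand $\B_{g_h,q}$ about $(g_0,q^\flat)$, and $\B_{g_h}$ about $(g_0,0)$, by means of \eqref{born}. The waves are $O(1)$ in $L^2_{\rm loc}$ and $O(h^{-2})$ in $H^2_{\rm loc}$, so the remainders are $O(h^{3r/2})$. Using \eqref{same} and \eqref{noecho}, we get
\[
\eps\sum_lc_l\int\delta^{jk}\big(\p_ju_l^\flat\,\p_kw_l^\flat-\p_ju_l\,\p_kw_l\big)
=\int q^\sharp\sum_lc_l\,u_l^\flat w_l^\flat+O(h^{3r/2}).
\]
By \eqref{annih}, the right side is $O(h^{5r/4-2})$. Since $r\geq26$, this is $O(h^{m+1/2})$.

Let $I_-$ and $I_+$ be the integrals of $|\det g_0|^{-1/2}q^\flat$ along the incoming and outgoing legs, in the affine parameters determined by their covectors. By \eqref{shift}, for the first pair of rays we have
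\[
\p_ju^\flat\,\p_kw^\flat-\p_ju\,\p_kw=-\tfrac i2\,h^{-1-n/2}\,\xi_j\eta_k\,(I_--I_+)\,\rho\,e^{i\zeta\cdot x/h}e^{-|X|^2/2}pp'+O(1)
\]
in $L^1_{\rm loc}$. The same formula holds for the second pair, with its own covectors and integrals.

Now integrate against $\delta$. The summands of $\delta$ that come from the other configurations have a different vertex or a different frequency. Their integrals against the displayed main term are therefore $O(h^\infty)$. The second pair makes no leading contribution, because $\kappa(\tilde\xi,\tilde\eta)=0$. The left side of the preceding identity is thus
\[
c\,h^m(I_--I_+)+O(h^{m+1/2}),\qquad c\neq0,
\]
where $I_\pm$ refer to the first pair. Hence $I_--I_+=O(h^{1/2})$.

This holds in all four configurations, with the same potential. Doubling $\xi$ halves $I_-$ and leaves $I_+$ unchanged. So $I_-=O(h^{1/2})$ at both $x_0$ and $x_1$. Subtracting, we find that the integral of $|\det g_0|^{-1/2}q^\flat$ along $a$ from $x_0$ to $x_1$ tends to zero. This is impossible, since $q$ has constant sign and satisfies $|q|\geq1/L$ on $U$.
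\end{proof}

\section{Proofs}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Let $\mathcal G$ be the intersection of the residual subsets of $\X$ given by Propositions~\ref{generic} and~\ref{pot}. For $g\in\mathcal G$, Section~\ref{sec:1} and Proposition~\ref{geom} give a conformal diffeomorphism $\Phi:D\to D'$. It is the identity on a neighborhood $V_0\subset V\cap D$ of $\mu((-1,1))$.

Write $\Phi^*g'=\Omega^{4/(n-1)}g$. Then $\Omega\in C^{m-2}(D)$ and $\Omega=1$ on $V_0$. The potential $q$ in \eqref{conj} is of class $C^{m-4}$ and vanishes on $V_0$. The diamonds are causally convex, so \eqref{conj} and the equality of the data show that $\B_{g,q}=\B_g$ for sources and receivers in $V_0$.

Let $x\in D\setminus\mu$. Take incoming and outgoing optimal rays $a$ and $b$ at $x$, and move their ends slightly inward, within $V_0$. If they have the same direction at $x$, tilt $b$ slightly. By Lemma~\ref{achr}, both legs remain achronal when prolonged slightly beyond their ends in $V_0$. A second common point of $a^+$ and $b^-$ would contradict this, so the broken ray is simple.

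Choose small cones $\Gamma_\pm$ about its ends, with $\overline{O_\pm}\subset V_0$. Cut off $q$ outside a neighborhood of the compact set $J^+(\overline{O_-})\cap J^-(\overline{O_+})\subset D$. This does not affect \eqref{same}. Proposition~\ref{pot} gives $q(x)=0$. Hence $\Box_g\Omega=0$ in $D$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Apply Theorem~\ref{thm1} to longer and longer segments of $\mu$. By Lemma~\ref{cont} the resulting maps are compatible. They give $\Phi$ and $\Omega$ on all of $M$, with the stated image.

Both $\Phi$ and the identity are conformal maps on $V_1$, and they agree near $\mu$. Any two points of $V_1$ are joined within $V_1$ by a finite chain of ray segments, traversed in either direction. So Lemma~\ref{cont} shows that $\Phi=\mathrm{id}$, and hence $\Omega=1$, on $V_1$. Thus $\Omega-1$ solves the wave equation and vanishes near a Cauchy hypersurface. It is therefore zero.
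\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Take the residual set of wave speeds in Proposition~\ref{generic}. Proposition~\ref{geom} gives a map $\Phi$ on $D$ that is conformal from $-v^2dt^2+dx^2$ to $-v'^2dt^2+dx^2$ and is the identity near $\mu$. It remains to show that $\Phi$ preserves the Cartesian coordinates.

The time slices are totally geodesic for both of these metrics. Let $S$ be the slice of $D_0$ at time $t_0$. Total umbilicity is conformally invariant, so $\Sigma=\Phi(S)$ is a connected, totally umbilic, spacelike hypersurface. Let $\nu$ be its future unit normal, and let its shape operator be $\lambda\,\mathrm{Id}$. Along a unit speed geodesic $\gamma$ of $\Sigma$, the Gauss, Weingarten and Codazzi equations give
\[
\nabla_{\dot\gamma}\dot\gamma=\lambda\nu,\qquad \nabla_{\dot\gamma}\nu=\lambda\dot\gamma,\qquad (n-1)\dot\lambda=-\operatorname{Ric}(\nu,\dot\gamma).
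\]
This is a closed system of ordinary differential equations. The straight lines of the slice $\{t=t_0\}$ also solve it, with $\lambda=0$.

Consider the set of points of $\Sigma$ at which $t=t_0$, the normal $\nu$ is the normal of that slice, and $\lambda=0$. This set is closed, and it contains the points near $\mu$. It is open by uniqueness for the system. Hence $\Sigma\subset\{t=t_0\}$.

The restriction of $\Phi$ to $S$ is now a conformal map between domains of Euclidean $\R^n$. It is real analytic, by Liouville's theorem if $n\geq3$ and by the Cauchy--Riemann equations if $n=2$. It is the identity on an open set, and hence on all of $S$. Thus $\Phi=\mathrm{id}$ on the open set $D_0$. The light cones agree there, so $v=v'$ on $D_0$.

If $\mu$ is a segment of the time axis, then $D_0$ contains the double cone with the same tips and speed $\inf v$. This gives the last assertion.
\end{proof}

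\section{Conclusion}\label{sec:conc}

We have shown that the diffraction points on which Dix's method relies are present at every point of a generic $C^m$ medium. Their echoes can be distinguished from multiple scattering in any medium of the same class. The argument does not use unique continuation for the wave equation, and so it applies to arbitrary time dependence. The rays of the echoes determine the conformal class in the whole causal diamond, and their amplitudes determine the conformal factor up to its natural gauge. This gives generic uniqueness in the Lorentzian Calder\'on problem, from local data and with no condition on curvature, conjugate points or trapping. We have not addressed stability. We also leave open whether the same conclusion holds for a residual set of $C^\infty$ metrics.

\appendix
\section{Gaussian beams with a potential}

Let $g_0$ be smooth. Along a ray $a$ take coordinates $(s,\theta)$ in which $a=\{\theta=0\}$. Let $\varphi$ be a beam phase such that $\nabla\varphi=\p_s$ on $a$ and $g_0(\nabla\varphi,\nabla\varphi)$ vanishes to infinite order on $a$. Let the function $Q=|\det g_0|^{-1/2}q^\flat$ be bounded in $C^r$ and vanish near the place where the beam is launched. Up to a term that vanishes to infinite order on $a$,
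\[
h\,e^{-i\varphi/h}(\Box_{g_0}+Q)\,e^{i\varphi/h}=i\big(2\nabla\varphi\cdot\p+\Box_{g_0}\varphi\big)+h\Box_{g_0}+hQ .
\]

Put $\theta=\sqrt h\,\Theta$ and expand the coefficients by Taylor's formula. The operator becomes $\sum_lh^{l/2}L_l$, where the coefficients of $L_l$ are polynomials in $\Theta$. These operators have the following structure.
\begin{itemize}
\item $L_0$ is $2i\p_s$ plus an operator in $\Theta$ that does not raise the degree of polynomials.
\item $L_1$ contains at most one derivative in $s$, and each later $L_l$ at most two.
\item The potential enters $L_l$ only for $l\geq2$, through its transversal derivatives of order $l-2$. In $L_2$ it enters as multiplication by $Q(s,0)$.
\end{itemize}
The equations
\[
L_0A_j=-\sum_{1\le l\le j}L_lA_{j-l}
\]
for polynomials $A_j(s,\cdot)$ are therefore finite systems of linear ordinary differential equations in $s$.

First solve them for $Q=0$, prescribing the polynomial $A_0$ at the vertex and taking $A_j=0$ there for $j\geq1$. Call the solutions $A_j^0$. Then solve them for the given $Q$, with $A_j=A_j^0$ at the place of launching. By induction, the coefficients of $A_j$ are bounded in $C^{r+3-j}$ for $2\leq j\leq r-2$. Their degrees are bounded independently of $Q$.

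Truncate the series at $j=r-2$. Since $\operatorname{Im}\varphi\asymp|\theta|^2$, the resulting beam solves the equation up to an error $O(h^{(r-3)/2})$ in $L^2$. The source $f$ that launches it, defined as in Section~\ref{beams}, does not depend on $Q$. The energy estimate gives
\begin{equation}\label{exp}
G_{g_0,q^\flat}f=\chi\,h^{-n/4}e^{i\varphi/h}\sum_{j\leq r-2}h^{j/2}A_j\big(s,\theta/\sqrt h\big)+O(h^J)\quad\text{in }H^1_{\rm loc},
\end{equation}
where $\chi$ includes the cutoff to the tube. Finally, $A_0=A_0^0$ and $A_1=A_1^0$, while $L_0(A_2-A_2^0)=-Q(s,0)A_0$. Hence
\begin{equation}\label{shift}
A_2-A_2^0=\frac i2\Big(\int_{s_*}^sQ(s',0)\,ds'\Big)A_0 ,
\end{equation}
where $s_*$ is the parameter at which the beam is launched. At the vertex the integral equals $I_-$ for a forward beam and $-I_+$ for a backward beam.

\end{document}
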